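\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red,urlcolor=red]{hyperref}

\setenumerate{label=(\alph*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}

\calclayout

\begin{document}

\title[A Banach lattice with a basis and without the PAP]{A Banach lattice with a basis and without the positive approximation property}
\author{Claude}
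\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the approximation property of a Banach lattice does not imply the positive approximation property. For every $p\in(2,\infty)$ we construct a closed sublattice of $\ell^p(L^2)$ which has a Schauder basis and carries a positive nuclear operator of trace $-1$. Its identity cannot be approximated, uniformly on compact sets, even by positive compact operators. The approximation property is obtained from a signed version of the dyadic averaging operators. The same tools give a Banach lattice with the positive approximation property and without the bounded approximation property, and another one which has both of these but fails the bounded positive approximation property. Thus only the trivial implications hold among these four properties.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A Banach space has the approximation property when its identity is a limit of finite rank operators, uniformly on compact sets. This notion goes back to Grothendieck \cite{Gro55}. In 1973, Enflo \cite{Enf73} found a space without it, and Figiel and Johnson \cite{FigJoh73} showed that the approximating operators cannot always be taken uniformly bounded. In 1976, Szankowski \cite{Sza76} proved that the property may fail for Banach lattices, and indeed for uniformly convex ones.

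In the classical Banach lattices, the identity is approximated by coordinate projections, conditional expectations, or partitions of unity. All of these are positive operators. This leads to the positive approximation property, studied by Nielsen \cite{Nie88} and later by Blanco \cite{Bla16}, and to the following question (cf. \cite[Problem 2.18]{Cas01}):
\begin{equation}\label{eq:question}
\parbox{11.5cm}{\begin{center}
does every Banach lattice with the approximation property have the positive approximation property?
\end{center}}
\end{equation}
To the best of our knowledge, it has remained open, even for reflexive lattices with a Schauder basis. We give a negative answer. Specifically, we show (cf. Theorem \ref{thm:main}) that
\begin{equation}\label{eq:answer}
\parbox{11.5cm}{\begin{center}
for every $p\in(2,\infty)$ there is a closed sublattice of $\ell^p(L^2)$ which has a Schauder basis and the metric approximation property, and fails the positive approximation property.
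\end{center}}
\end{equation}
This lattice is uniformly convex. The failure persists if positive finite rank operators are replaced by positive compact operators, with no restriction on their norms.

A related result appears in the recent work of Mar\'{\i}n \cite{Mar26}. There, one sequence of dyadic averaging operators is controlled in several lattice norms at the same time. This yields the bounded approximation property, and it allows smallness at one endpoint to be interpolated with boundedness at the other. We also work with dyadic averages, for a norm assembled from infinitely many lattice seminorms. Since averages are positive, they cannot be used unchanged for \eqref{eq:answer}. We therefore replace the average over the last generation of cubes by a signed kernel of Fej\'er type.

The negative half of \eqref{eq:answer} builds on \cite{Sza76} (see also \cite[Section 1.g]{LinTza79}), which is the closest earlier construction. From it we take the mixed norms attached to transversal partitions, as well as the comparison of traces at consecutive scales, an idea originating in \cite{Enf73}. In Szankowski's lattice these devices obstruct all compact operators. The new point is to weaken them so that they obstruct the positive ones and let suitable signed ones through.

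The mechanism can be described in terms of Fourier multipliers on a finite group $\F_2^d$. Roughly speaking, our norm asks that the symbol of a bounded multiplier vary slowly along the edges of a certain Cayley graph. A tent function of the distance to the origin does so, and its support is small. The symbol of a positive multiplier, however, is positive definite. If the graph is an expander, a slowly varying positive definite function stays close, on average over the whole group, to its value at the origin. We obtain the graph from a linear code with large distance. The expansion of such Cayley graphs is classical (cf. \cite{AloRoi94}), and Khot and Naor \cite{KhoNao06} used codes in a related way to obstruct metric embeddings.

Sections \ref{sec:prelim} and \ref{sec:dyadic} contain the definitions and the dyadic tools, and \eqref{eq:answer} is proved in Section \ref{sec:main}. In Section \ref{sec:bounded} we use the same tools with a different norm, and we show (cf. Theorem \ref{thm:bounded}) that
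\begin{equation}\label{eq:answer2}
\parbox{11.5cm}{\begin{center}
the positive approximation property does not imply the bounded approximation property, and the two together do not imply the bounded positive approximation property.
\end{center}}
\end{equation}
In particular, the phenomenon discovered by Figiel and Johnson occurs among separable Banach lattices with order continuous norm. We are not aware of an earlier lattice example.

Section \ref{sec:applications} draws three consequences. We list all possible combinations of the four approximation properties, we show that the trace of a positive operator can be negative, and we observe that our examples lie outside the scope of the maximal function criterion of \cite{Mar26}.

\section{Preliminary matters}\label{sec:prelim}

All Banach spaces are real, and operators are linear and bounded. A {\tt Banach} {\tt function} {\tt lattice} over a $\sigma$-finite measure space is a Banach space $\X$ of classes of measurable functions with the following property: if $f$ is measurable, $g\in\X$, and $|f|\leq|g|$ a.e., then $f\in\X$ and $\|f\|_\X\leq\|g\|_\X$. Its norm is {\tt order} {\tt continuous} if $\|f_k\|_\X\to0$ for every sequence in $\X$ that decreases to $0$ a.e. An operator $T$ on a Banach lattice is {\tt positive} if $Tf\geq0$ whenever $f\geq0$. We write $\F_q$ for the field with $q$ elements and $\E$ for expectation.

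\begin{definition}
A Banach lattice $X$ has the {\tt approximation} {\tt property} (AP) if, given a compact set $K\subseteq X$ and $\varepsilon>0$, some finite rank operator $T:X\to X$ satisfies
\begin{equation}
\sup_{f\in K}\|f-Tf\|_X<\varepsilon.
\end{equation}
If $T$ can always be taken positive, $X$ has the {\tt positive} {\tt approximation} {\tt property} (PAP). If $T$ can always be taken with $\|T\|\leq C$, then $X$ has the {\tt bounded} {\tt approximation} {\tt property} (BAP) with constant $C$. For $C=1$ this is the {\tt metric} {\tt approximation} {\tt property}. If $T$ can always be taken positive and with $\|T\|\leq C$, then $X$ has the {\tt bounded} {\tt positive} {\tt approximation} {\tt property} (BPAP) with constant $C$.
\end{definition}

The following two standard lemmas will be used to prove and to disprove these properties. The first is the argument used in \cite[Theorem 4.3]{Mar26}.

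\begin{lemma}\label{lem:criterion}
Let $T_n$ be finite rank operators on a Banach lattice $X$, and let $C\geq1$. Assume that $\limsup_n\|T_n\|\leq C$ and that $T_nf\to f$ for all $f$ in a dense subset of $X$. Then $X$ has the BAP with constant $C$. If every $T_n$ is positive, then $X$ has the BPAP with constant $C$.
\end{lemma}

\begin{proof}
After multiplying $T_n$ by positive scalars which tend to $1$, we may assume that $\|T_n\|\leq C$. Given a compact set $K$ and $\varepsilon>0$, cover $K$ by finitely many balls of radius $\varepsilon$ with centers in the dense subset. Then $\limsup_n\sup_{f\in K}\|f-T_nf\|_X\leq(1+C)\varepsilon$.
\end{proof}

The second is the easy direction of Grothendieck's trace criterion, in the setting of positive operators (cf. \cite[Section 1.e]{LinTza77} and \cite{Nie88}).

\begin{lemma}\label{lem:obstruction}
Let $X$ be a Banach lattice, and let $f_i\in X$ and $g_i\in X^*$ satisfy $\sum_i\|g_i\|\,\|f_i\|<\infty$. Assume that
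\begin{equation}\label{eq:obstruction}
\sum_i g_i(f_i)=-1,\qquad \sum_i g_i(Tf_i)\geq0\quad\text{for every positive compact }T:X\to X.
\end{equation}
Then there is a compact set $K\subseteq X$ such that $\sup_{f\in K}\|f-Tf\|_X\geq1$ for every positive compact $T:X\to X$. In particular, $X$ fails the PAP.
\end{lemma}

\begin{proof}
We may assume that $\|f_i\|=1$ for all $i$. Choose positive numbers $t_i\to0$ with $\sum_i\|g_i\|/t_i\leq1$, and let $K:=\{t_if_i\}_i\cup\{0\}$. If $T$ is positive and compact, then
\[
1\leq\sum_i g_i(Tf_i-f_i)\leq\sup_{f\in K}\|f-Tf\|_X. \qedhere
\]
\end{proof}

We also need a special case of the Gilbert--Varshamov bound \cite{Gil52,Var57}.

\begin{lemma}\label{lem:code}
For every $d\geq1$ there are nonzero vectors $\xi_1,\dots,\xi_{8d}\in\F_2^d$, not necessarily distinct, such that
\begin{equation}\label{eq:code}
\#\{\lambda:\xi_\lambda\cdot z=1\}\geq2d\qquad\text{for every }z\in\F_2^d\setminus\{0\}.
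\end{equation}
In particular, these vectors span $\F_2^d$.
\end{lemma}

\begin{proof}
Choose the $\xi_\lambda$ independently and uniformly in $\F_2^d$. For fixed $z\neq0$, the left-hand side of \eqref{eq:code} is binomial with parameters $8d$ and $1/2$. By Hoeffding's inequality, it is smaller than $2d$ with probability at most $e^{-d}$. Since $2^de^{-d}<1$, some choice satisfies \eqref{eq:code}. Replacing the zero vectors in the list by nonzero ones preserves \eqref{eq:code}.
\end{proof}

\section{Dyadic tiles and signed averaging operators}\label{sec:dyadic}

Throughout this section, $\{d_n\}_{n\geq1}$ and $\{q_n\}_{n\geq1}$ are sequences of powers of $2$ such that
\begin{equation}\label{eq:admissible}
16\leq16d_{n+1}\leq q_n\quad\text{ and }\quad q_n^2\leq2^{d_n}\qquad\text{for every }n\geq1.
\end{equation}
Let $\Sigma:=\prod_{n\geq1}\F_2^{d_n}$, with its Haar probability measure $\mu$. We write $\|\cdot\|_s$ for the norm of $L^s=L^s(\Sigma,\mu)$.

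A {\tt cube} of generation $n$ is a set obtained by prescribing the coordinates $x_1,\dots,x_n$ of $x\in\Sigma$. These cubes form a partition $\D_n$ of $\Sigma$ into $N_n:=2^{d_1+\dots+d_n}$ sets, and $\D_0:=\{\Sigma\}$. Binary expansions identify $\Sigma$ with $[0,1]$, up to null sets, and cubes with dyadic intervals. A function is $\D_n$-{\tt measurable} if it is constant on each cube in $\D_n$. It is a {\tt step} {\tt function} if this happens for some $n$. The dyadic averaging operators are
\begin{equation}
P_nf:=\sum_{Q\in\D_n}\frac{\one_Q}{\mu(Q)}\int_Qf\,d\mu.
\end{equation}

\subsection{Tiles}

Fix $n\geq1$. By \eqref{eq:admissible}, we may identify the set $\F_2^{d_n}$ with $\F_{q_n}^2\times Z_n$ for some finite set $Z_n$. A {\tt plane} of generation $n$ is a subset of $\Sigma$ obtained by prescribing $x_1,\dots,x_{n-1}$ and the $Z_n$-component of $x_n$. It lies in one cube of $\D_{n-1}$, and it is the union of $q_n^2$ cubes of $\D_n$, which are indexed by the points $(\alpha,\beta)\in\F_{q_n}^2$. A {\tt line} of slope $\sigma\in\F_{q_n}$ is the union of the $q_n$ cubes of one plane which satisfy an equation $\beta=\sigma\alpha+c$.

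Set $M_n:=8d_{n+1}$. Let $\xi_{n,1},\dots,\xi_{n,M_n}$ be the vectors given by Lemma \ref{lem:code} for $d=d_{n+1}$, and define
\begin{equation}
\chi_{n,\lambda}(x):=(-1)^{\xi_{n,\lambda}\cdot x_{n+1}},\qquad 1\leq\lambda\leq M_n.
\end{equation}
Since $2M_n\leq q_n$, we can fix an injective map $\sigma_n:\{1,\dots,M_n\}\times\{-1,1\}\to\F_{q_n}$.

\begin{definition}
A {\tt tile} of generation $n$ and type $\lambda$ is a set of the form
\begin{equation}
B=\ell\cap\{\chi_{n,\lambda}=s\},
\end{equation}
where $s\in\{-1,1\}$ and $\ell$ is a line of generation $n$ with slope $\sigma_n(\lambda,s)$. The {\tt partner} of $B$ is the set $B':=\ell\setminus B$. We denote by $\B_{n,\lambda}$ the family of tiles of generation $n$ and type $\lambda$, and we set $\B_n:=\bigcup_\lambda\B_{n,\lambda}$.
\end{definition}

A tile occupies exactly half of each cube of its line. Hence it determines its line, and the slope of the line determines $\lambda$ and $s$. Tiles of generation $n$ are unions of cubes of $\D_{n+1}$, and
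\begin{equation}
\mu(B)=\mu(B')=a_n:=\frac{q_n}{2N_n}\qquad\text{for every }B\in\B_n.
\end{equation}

\begin{lemma}\label{lem:tiles}
For every $n\geq1$, the following holds:
\begin{enumerate}
\item For each $\lambda$, every plane of generation $n$ is partitioned by $2q_n$ tiles in $\B_{n,\lambda}$, and also by their partners. In particular, $\B_{n,\lambda}$ is a partition of $\Sigma$ and $\#\B_n=M_n/a_n$.
\item $\mu(A\cap B')\leq a_n/q_n$ for all $A,B\in\B_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $q_n$ lines of slope $\sigma_n(\lambda,s)$ in a plane $\Gamma$ partition $\Gamma$. The corresponding tiles partition $\Gamma\cap\{\chi_{n,\lambda}=s\}$, and their partners partition $\Gamma\cap\{\chi_{n,\lambda}=-s\}$. This gives $(a)$. In $(b)$, the intersection is empty if $A=B$. Otherwise, the lines of $A$ and $B$ are different and share at most one cube $Q\in\D_n$, and $\mu(B'\cap Q)\leq a_n/q_n$.
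\end{proof}

\subsection{Signed averaging operators}

The characters of $\Sigma$ are the Walsh functions $\psi_\eta(x):=(-1)^{\sum_k\eta_k\cdot x_k}$, where $\eta_k\in\F_2^{d_k}$ and $\eta_k=0$ for all large $k$. They form an orthonormal basis of $L^2$. For $\zeta\in\F_2^{d_{n+1}}$, let $|\zeta|_n$ be the least number of terms in a representation of $\zeta$ as a sum of vectors $\xi_{n,\lambda}$, with $|0|_n=0$.

\begin{definition}
Given a real number $L_n\geq1$, the {\tt signed} {\tt averaging} {\tt operator} $S_n:L^2\to L^2$ is defined by
\begin{equation}\label{eq:Sn}
S_n\psi_\eta:=
\begin{cases}
\max\big\{0,\,1-|\eta_{n+1}|_n/L_n\big\}\,\psi_\eta&\text{if }\eta_k=0\text{ for all }k>n+1,\\[2pt]
0&\text{otherwise.}
\end{cases}
\end{equation}
We also set $R_n:=(M_n+1)^{L_n}$.
\end{definition}

The choice $L_n=1$ gives $S_n=P_n$. Larger values of $L_n$ reduce the interaction between a tile and its partner, as item $(c)$ below shows.

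\begin{proposition}\label{prop:Sn}
For every $n\geq1$ and $f\in L^2$, the following holds:
\begin{enumerate}
\item $S_nf$ is $\D_{n+1}$-measurable, and $S_nf=f$ if $f$ is $\D_n$-measurable. Moreover, $S_nS_m=S_mS_n=S_n$ for $m>n$.
\item $\|\one_AS_nf\|_2\leq\|\one_Af\|_2$ whenever $A$ is a union of cubes of $\D_n$. This applies to $A=\Sigma$ and to every $A\in\B_k$ with $k<n$.
\item $\|\one_BS_nf\|_2\leq\|\one_Bf\|_2+L_n^{-1}\|\one_{B'}f\|_2$ for every $B\in\B_n$.
\item $\|\one_QS_nf\|_\infty\leq(N_nR_n)^{1/2}\|\one_Qf\|_2$ for every $Q\in\D_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item $(a)$ follows at once from \eqref{eq:Sn}. The symbol of $S_n$ takes values in $[0,1]$ and does not depend on $\eta_1,\dots,\eta_n$. Hence $S_n$ is a contraction on $L^2$ which commutes with multiplication by $\D_n$-measurable functions. This proves $(b)$.

For $(c)$, let $B$ have type $\lambda$, and let $\chi$ denote multiplication by $\chi_{n,\lambda}$. The symbol of $\chi S_n\chi$ is obtained from that of $S_n$ by replacing $\eta_{n+1}$ with $\eta_{n+1}+\xi_{n,\lambda}$. This changes $|\eta_{n+1}|_n$ by at most $1$, so
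\begin{equation}
\|S_n-\chi S_n\chi\|_{L^2\to L^2}\leq L_n^{-1}.
\end{equation}
The set $B\cup B'$ is a union of cubes of $\D_n$, and $\chi_{n,\lambda}$ takes opposite constant values on $B$ and $B'$. Therefore,
\begin{equation}
\one_BS_nf=\one_BS_n(\one_Bf)+\tfrac12\one_B(S_n-\chi S_n\chi)(\one_{B'}f),
\end{equation}
and $(c)$ follows.

Finally, there are at most $R_n$ vectors $\zeta$ with $|\zeta|_n\leq L_n$. Thus the symbol of $S_n$ is supported on at most $N_nR_n$ characters, and the Cauchy--Schwarz inequality gives $\|S_nh\|_\infty\leq(N_nR_n)^{1/2}\|h\|_2$ for $h\in L^2$. Taking $h=\one_Qf$ yields $(d)$.
\end{proof}

\subsection{Testing operators against kernels}

Write $(g\otimes f)(x,y):=g(x)f(y)$. A {\tt step} {\tt kernel} is a finite sum $h=\sum_ig_i\otimes f_i$, where the $f_i$ and $g_i$ are step functions. Let $\X$ be a Banach function lattice over $(\Sigma,\mu)$ which contains $L^\infty$ and embeds continuously in $L^1$. For an operator $T$ on $\X$, set
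\begin{equation}
\langle T,h\rangle:=\sum_i\int_\Sigma g_i\,Tf_i\,d\mu.
\end{equation}
By bilinearity, this depends only on $T$ and $h$. Expanding $h$ in the kernels $\one_Q\otimes\one_{\widetilde Q}$, with $Q,\widetilde Q\in\D_m$ and $m$ large, we see that
\begin{equation}\label{eq:pairing}
\langle I,h\rangle=\int_\Sigma h(x,x)\,d\mu(x),\qquad\langle T,h\rangle\geq0\ \text{ if $T$ is positive and }h\geq0.
\end{equation}

We will use three families of step kernels:
\begin{align}
\delta_n&:=\sum_{Q\in\D_n}\one_Q\otimes\one_Q,\\
\delta_{n,\lambda}(x,y)&:=\delta_n(x,y)\prod_{1\leq j<\lambda}\frac{1+\chi_{n,j}(x)\chi_{n,j}(y)}{2},\\
w_n&:=\frac1{M_n}\sum_{B\in\B_n}(\one_B\otimes\one_{B'})\,\delta_n.\label{eq:wn}
\end{align}
Each kernel $\kappa\in\{\delta_n,\delta_{n,\lambda}\}$ is the indicator of an equivalence relation whose classes are unions of cubes of $\D_{n+1}$. Assigning independent uniform signs to the classes, we obtain a random step function $\varphi$ with
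\begin{equation}\label{eq:signs}
|\varphi|=1,\qquad\E\,\varphi=0,\qquad\E\,(\varphi\otimes\varphi)=\kappa.
\end{equation}
These expectations are finite averages.

\begin{lemma}\label{lem:kernels}
For every $n\geq1$, the kernel $w_n$ vanishes on the diagonal, and
\begin{gather}
\delta_n-\delta_{n+1}\leq4w_n,\label{eq:domination}\\
\delta_n-\delta_{n+1}=\sum_{\lambda=1}^{M_n}\sum_{B\in\B_{n,\lambda}}(\one_B\otimes\one_{B'})\,\delta_{n,\lambda}.\label{eq:exact}
\end{gather}
Moreover, $\langle T,\delta_n\rangle\to0$ as $n\to\infty$ for every compact operator $T$ on $\X$.
\end{lemma}

\begin{proof}
All the kernels in \eqref{eq:domination} and \eqref{eq:exact} vanish at $(x,y)$ unless $x$ and $y$ lie in the same cube of $\D_n$, so assume that they do. For each $\lambda$, the point $x$ belongs to exactly one $B\in\B_{n,\lambda}$, and $y$ belongs to the line of $B$. Thus $y\in B'$ if and only if $\chi_{n,\lambda}(x)\neq\chi_{n,\lambda}(y)$. It follows that $w_n(x,y)$ is the proportion of indices $\lambda$ with
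\begin{equation}\label{eq:differ}
\xi_{n,\lambda}\cdot(x_{n+1}+y_{n+1})=1.
\end{equation}
This proportion is $0$ if $x_{n+1}=y_{n+1}$. Otherwise it is at least $1/4$, by \eqref{eq:code}. This proves the first assertion and \eqref{eq:domination}. In \eqref{eq:exact}, the inner sum equals $1$ when $\lambda$ is the least index satisfying \eqref{eq:differ}, and it equals $0$ for every other $\lambda$. This proves \eqref{eq:exact}.

Now let $T$ be compact and $\varepsilon>0$. The set $\{T\varphi:|\varphi|=1\}$ is relatively compact in $L^1$. Cover it by $L^1$-balls of radius $\varepsilon$ centered at step functions $h_1,\dots,h_J$. Using \eqref{eq:signs} with $\kappa=\delta_n$, and the orthogonality of the signs, we get
\begin{equation}
|\langle T,\delta_n\rangle|=\Big|\E\int_\Sigma\varphi\,T\varphi\,d\mu\Big|
\leq\varepsilon+\sum_{j=1}^J\E\Big|\int_\Sigma\varphi h_j\,d\mu\Big|
\leq\varepsilon+N_n^{-1/2}\sum_{j=1}^J\|h_j\|_\infty.
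\end{equation}
The last assertion follows by letting $n\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\section{Failure of the positive approximation property}\label{sec:main}

\subsection{The lattice}

Fix $p\in(2,\infty)$. In this section, $C$ denotes constants which depend only on $p$. Set
\begin{equation}\label{eq:tau}
\tau:=\frac12-\frac1p,\qquad r:=\Big\lceil\frac1{2\tau}\Big\rceil\geq2,\qquad\text{so that}\quad\frac12\leq r\tau<\frac12+\tau<1.
\end{equation}
Let $d_1\geq16$ be the least power of $2$ such that $t^{6r}\leq2^{t/2}$ for all $t\geq d_1$. Define
\begin{equation}\label{eq:parameters}
d_{n+1}:=d_n^2,\qquad q_n:=d_{n+1}^{\,r},\qquad L_n:=d_{n+1}^{1/2+\tau},\qquad\omega_n:=(q_1\cdots q_n)^\tau,
\end{equation}
and $\omega_0:=1$. Then \eqref{eq:admissible} holds, so the notation and results of Section \ref{sec:dyadic} are available.

We record some numerical estimates. We have $N_n\leq2^{2d_n}$ and $\omega_n/\omega_{n-1}=q_n^\tau\geq d_{n+1}^{1/2}\geq2$. Since $q_k=d_k^{2r}$ and $d_1\cdots d_k\leq d_k^2$, we also have $\omega_ka_k^\tau\leq(d_k^{6r}2^{-d_k})^\tau\leq2^{-\tau d_k/2}$. Consequently,
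\begin{equation}\label{eq:tail}
\Theta_n:=\sum_{k>n}\omega_ka_k^\tau\leq C\,2^{-\tau d_{n+1}/2}\qquad\text{for every }n\geq0.
\end{equation}

\begin{definition}
For $f\in L^2$, let
\begin{equation}
\nu_n(f):=\Big(\frac1{M_n}\sum_{B\in\B_n}\|\one_Bf\|_2^p\Big)^{1/p},\qquad
\|f\|_\X:=\Big(\|f\|_2^p+\sum_{n\geq1}\omega_n^p\,\nu_n(f)^p\Big)^{1/p}.
\end{equation}
In the rest of this section, $\X$ is the space of all $f\in L^2$ with $\|f\|_\X<\infty$.
\end{definition}

Lemma \ref{lem:tiles}$(a)$ gives $M_n^{-1}\sum_{B\in\B_n}\|\one_Bf\|_2^2=\|f\|_2^2$. Interpolating between the exponents $2$ and $\infty$, we obtain
\begin{equation}\label{eq:interpolation}
\nu_n(f)\leq\|f\|_2^{2/p}\,\max_{B\in\B_n}\|\one_Bf\|_2^{2\tau}.
\end{equation}
In particular,
\begin{equation}\label{eq:nu}
\nu_n(f)\leq\|f\|_2\qquad\text{and}\qquad\nu_n(f)\leq a_n^\tau\|f\|_\infty.
\end{equation}

\begin{lemma}\label{lem:X}
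The space $\X$ is a Banach function lattice with order continuous norm, and it is lattice isometric to a closed sublattice of $\ell^p(L^2)$. Moreover, $L^\infty\subseteq\X\subseteq L^2$ with continuous inclusions, and step functions are dense in $\X$.
\end{lemma}

\begin{proof}
The map $f\mapsto\big(f,(\omega_nM_n^{-1/p}\one_Bf)_{n\geq1,\,B\in\B_n}\big)$ is an isometric lattice homomorphism of $\X$ into $\ell^p(L^2)$. Its range is closed, because every coordinate is a continuous function of the first one. The inclusion $L^\infty\subseteq\X$ follows from \eqref{eq:tail} and \eqref{eq:nu}.

Suppose that $f_k\to0$ a.e. and $|f_k|\leq g\in\X$. Dominated convergence, applied first to each integral and then to the sum, gives $\|f_k\|_\X\to0$. Thus the norm is order continuous and bounded functions are dense. If $f$ is bounded, then $P_nf\to f$ boundedly a.e., and hence in $\X$.
\end{proof}

\subsection{Approximation by signed averages}

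We estimate $S_n$ in all the seminorms $\nu_k$ simultaneously. The three cases $k<n$, $k=n$, and $k>n$ correspond to items $(b)$, $(c)$, and $(d)$ of Proposition \ref{prop:Sn}.

\begin{proposition}\label{prop:MAP}
Each $S_n$ is a finite rank operator on $\X$, and
\begin{equation}\label{eq:MAP}
\limsup_{n\to\infty}\|S_n\|_{\X\to\X}\leq1.
\end{equation}
As a consequence, $\X$ has the metric approximation property.
\end{proposition}

\begin{proof}
Fix $f\in\X$. By Proposition \ref{prop:Sn}$(b)$,
\begin{equation}\label{eq:low}
\|S_nf\|_2\leq\|f\|_2\qquad\text{and}\qquad\nu_k(S_nf)\leq\nu_k(f)\quad\text{for }k<n.
\end{equation}
Next, fix a type $\lambda$ and a plane $\Gamma$ of generation $n$. By Lemma \ref{lem:tiles}$(a)$ and H\"older's inequality,
\begin{equation}
\sum_{B\in\B_{n,\lambda},\,B\subseteq\Gamma}\|\one_{B'}f\|_2^p\leq\|\one_\Gamma f\|_2^p
\leq(2q_n)^{p\tau}\sum_{B\in\B_{n,\lambda},\,B\subseteq\Gamma}\|\one_Bf\|_2^p.
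\end{equation}
Sum over $\Gamma$ and $\lambda$. Then Proposition \ref{prop:Sn}$(c)$ and Minkowski's inequality give
\begin{equation}\label{eq:middle}
\nu_n(S_nf)\leq\Big(1+\frac{(2q_n)^\tau}{L_n}\Big)\nu_n(f).
\end{equation}
For the remaining generations, \eqref{eq:nu} and Proposition \ref{prop:Sn}$(d)$ yield
\begin{equation}\label{eq:high}
\sum_{k>n}\omega_k\nu_k(S_nf)\leq\Theta_n\|S_nf\|_\infty\leq\Theta_n(N_nR_n)^{1/2}\|f\|_2.
\end{equation}
Write $d=d_{n+1}$, so that $N_n^{1/2}\leq2^{\sqrt d}$. Combining \eqref{eq:low}, \eqref{eq:middle}, and \eqref{eq:high} with \eqref{eq:parameters} and \eqref{eq:tail}, we arrive at
\begin{equation}
\|S_n\|_{\X\to\X}\leq1+2\,d^{\,r\tau-1/2-\tau}+C\,2^{-\tau d/2}\,2^{\sqrt d}\,(8d+1)^{d^{1/2+\tau}/2}.
\end{equation}
By \eqref{eq:tau}, the last two terms tend to $0$ as $d\to\infty$. This proves \eqref{eq:MAP}. By Proposition \ref{prop:Sn}$(a)$, the operators $S_n$ have finite rank, and each step function is fixed by $S_n$ for all large $n$. Lemmas \ref{lem:criterion} and \ref{lem:X} finish the proof.
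\end{proof}

\subsection{The obstruction for positive operators}

We regard step functions as elements of $\X^*$ through integration against $\mu$. The key estimate is that a tile is small in $\X^*$ while its partner is small in $\X$.

\begin{lemma}\label{lem:partner}
For every $n\geq1$ and $B\in\B_n$,
\begin{equation}
\|\one_B\|_{\X^*}\,\|\one_{B'}\|_\X\leq C\,a_n\,d_{n+1}^{-\tau}.
\end{equation}
\end{lemma}

\begin{proof}
For $f\in\X$ we have $\int_B|f|\,d\mu\leq a_n^{1/2}\|\one_Bf\|_2\leq a_n^{1/2}M_n^{1/p}\nu_n(f)$. Hence
\begin{equation}\label{eq:dual}
\|\one_B\|_{\X^*}\leq a_n^{1/2}M_n^{1/p}\omega_n^{-1}.
\end{equation}
On the other hand, \eqref{eq:interpolation} gives
\begin{equation}
\nu_k(\one_{B'})\leq a_n^{1/2}\cdot
\begin{cases}
1&\text{if }k<n,\\
q_n^{-\tau}&\text{if }k=n,\\
(a_k/a_n)^\tau&\text{if }k>n,
\end{cases}
\end{equation}
where the case $k=n$ uses Lemma \ref{lem:tiles}$(b)$. Therefore,
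\begin{equation}\label{eq:primal}
\|\one_{B'}\|_\X\leq a_n^{1/2}\Big(\sum_{k=0}^{n-1}\omega_k+\omega_nq_n^{-\tau}+a_n^{-\tau}\Theta_n\Big)\leq C\,a_n^{1/2}\omega_{n-1}.
\end{equation}
Indeed, the first term in parentheses is at most $2\omega_{n-1}$ and the second equals $\omega_{n-1}$. The third is at most $C$, by \eqref{eq:tail} and the inequalities $a_n^{-1}\leq N_n\leq2^{2d_n}\leq2^{d_{n+1}/2}$. The product of the bounds \eqref{eq:dual} and \eqref{eq:primal} is
\[
C\,a_nM_n^{1/p}q_n^{-\tau}\leq C\,a_n(8d_{n+1})^{1/p}d_{n+1}^{-1/2},
\]
which gives the result.
\end{proof}

\begin{proposition}\label{prop:noPAP}
There are $f_i\in\X$ and $g_i\in\X^*$ with $\sum_i\|g_i\|\,\|f_i\|<\infty$ which satisfy \eqref{eq:obstruction}. In particular, $\X$ fails the PAP.
\end{proposition}

\begin{proof}
Let $\varphi$ be as in \eqref{eq:signs} with $\kappa=\delta_n$. By \eqref{eq:wn},
\begin{equation}
w_n=\frac1{M_n}\sum_{B\in\B_n}\E\big[(\varphi\one_B)\otimes(\varphi\one_{B'})\big].
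\end{equation}
Multiplication by $\varphi$ is an isometry of $\X$ and of $\X^*$, and $\#\B_n=M_n/a_n$. By Lemma \ref{lem:partner}, this formula expresses $w_n$ as a finite sum of kernels $g\otimes f$ with
\[
\sum\|g\|_{\X^*}\|f\|_\X\leq C\,d_{n+1}^{-\tau}.
\]
These bounds are summable in $n$. List the terms of $-\delta_1,4w_1,4w_2,\dots$ in a single sequence $\{g_i\otimes f_i\}_i$. Then $\sum_i\|g_i\|\,\|f_i\|<\infty$ and
\begin{equation}\label{eq:functional}
\sum_ig_i(Tf_i)=\lim_{m\to\infty}\Big\langle T,\,4\sum_{n=1}^mw_n-\delta_1\Big\rangle
\end{equation}
for every operator $T$ on $\X$.

By Lemma \ref{lem:kernels}, the kernel in \eqref{eq:functional} equals $-1$ on the diagonal, and it is bounded below by $-\delta_{m+1}$ everywhere. In view of \eqref{eq:pairing}, the limit is $-1$ for $T=I$. If $T$ is positive and compact, then \eqref{eq:pairing} and the last assertion of Lemma \ref{lem:kernels} show that the limit is at least $-\lim_m\langle T,\delta_{m+1}\rangle=0$. Thus \eqref{eq:obstruction} holds, and Lemma \ref{lem:obstruction} applies.
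\end{proof}

Propositions \ref{prop:MAP} and \ref{prop:noPAP} already answer \eqref{eq:question}.

\subsection{Passing to a lattice with a basis}

It is a classical idea that a basis can be produced by adding a suitable sum of finite-dimensional spaces (cf. \cite{JohRosZip71,Lus96}). We give the argument in full, since here the added space has to be a lattice.

\begin{theorem}\label{thm:main}
For every $p\in(2,\infty)$ there is a Banach function lattice $\V$ with the following properties:
\begin{enumerate}
\item $\V$ is lattice isometric to a closed sublattice of $\ell^p(L^2)$. In particular, it is uniformly convex.
\item $\V$ has a Schauder basis and the metric approximation property.
\item There are $f_i\in\V$ and $g_i\in\V^*$ with $\sum_i\|g_i\|\,\|f_i\|<\infty$ which satisfy \eqref{eq:obstruction}. Hence there is a compact set $K\subseteq\V$ such that
\begin{equation}
\sup_{f\in K}\|f-Tf\|_\V\geq1\quad\text{for every positive compact }T:\V\to\V,
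\end{equation}
and $\V$ fails the PAP.
\end{enumerate}
\end{theorem}

\begin{proof}
All direct sums in this proof are $\ell^p$-sums. Let $E_n$ be the sublattice of $\X$ formed by the $\D_{n+1}$-measurable functions. Set $H_0:=\{0\}$, $H_n:=E_1\oplus\dots\oplus E_n$, and
\begin{equation}
\W:=\X\oplus\bigoplus_{n\geq1}E_n,\qquad\V:=\W\oplus\bigoplus_{n\geq1}H_{n-1}.
\end{equation}
Thus $\V$ is the $\ell^p$-sum of $\X$ and countably many finite-dimensional sublattices of $\X$. Lemma \ref{lem:X} gives $(a)$, and Proposition \ref{prop:MAP} gives the metric approximation property.

For $(c)$, take the sequences from Proposition \ref{prop:noPAP}, regard $f_i$ as an element of $\V$, and compose $g_i$ with the coordinate projection onto $\X$. Condition \eqref{eq:obstruction} persists, because the compression to $\X$ of a positive compact operator on $\V$ is positive and compact.

It remains to find a basis. Since $S_n\X\subseteq E_n$, we may define $J_n:E_n\to\X\oplus E_n$ and $A_n:\X\oplus E_n\to E_n$ by
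\begin{equation}
J_ne:=\big(e,(I-S_n)e\big),\qquad A_n(f,e):=(2I-S_n)S_nf+(I-S_n)e.
\end{equation}
These operators are bounded uniformly in $n$, and $A_nJ_n=2S_n-S_n^2+(I-S_n)^2=I$ on $E_n$. Hence $J_nA_n$ is a projection onto $J_nE_n$. For $z=(f,e_1,e_2,\dots)\in\W$, set
\begin{equation}
\Pi_nz:=\big(A_n(f,e_n),\,e_1,\dots,e_{n-1},\,(I-S_n)A_n(f,e_n),\,0,0,\dots\big).
\end{equation}
Then the $\Pi_n$ are uniformly bounded projections on $\W$, and $\Pi_n\W$ is isomorphic to $H_n$ with constants independent of $n$.

If $f$ is $\D_m$-measurable and $e_k=0$ for all $k\geq m$, then $\Pi_mz=z$. This shows that $\Pi_m\to I$ pointwise on $\W$ and that $\Pi_m\Pi_n=\Pi_n$ for $m>n$. Also, $\Pi_nz$ depends only on $S_nf,e_1,\dots,e_n$. For $m>n$ these data are unchanged by $\Pi_m$, because $S_nS_m=S_n$ implies $S_nA_m(f,e_m)=S_nf$. Thus $\Pi_n\Pi_m=\Pi_n$ as well.

Consequently, the spaces $F_n:=(\Pi_n-\Pi_{n-1})\W$, with $\Pi_0:=0$, form a finite-dimensional decomposition of $\W$. The spaces $F_n\oplus H_{n-1}$ then form a finite-dimensional decomposition of $\V$. Moreover,
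\begin{equation}
F_n\oplus H_{n-1}\simeq F_n\oplus\Pi_{n-1}\W\simeq\Pi_n\W\simeq H_n,
\end{equation}
with constants independent of $n$. Each $H_n$ has a $1$-unconditional basis, given by indicators of cubes. Hence the blocks $F_n\oplus H_{n-1}$ have bases with uniformly bounded basis constants. Listing these bases one after another gives a Schauder basis of $\V$.
\end{proof}

\section{The positive approximation property without uniform bounds}\label{sec:bounded}

We now turn to \eqref{eq:answer2}. As in \cite{FigJoh73}, we first build spaces whose approximation constants are finite but large, and then take a direct sum.

\subsection{A lattice normed along branches}

Fix powers of two $d$ and $q$ with
\begin{equation}\label{eq:dq}
16\leq16d\leq q\qquad\text{and}\qquad q^2\leq2^d.
\end{equation}
We use Section \ref{sec:dyadic} with $d_n=d$ and $q_n=q$ for all $n$. Thus $M_n=8d$, $N_n=2^{nd}$, and $a_n=q\,2^{-nd-1}$. Set
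\begin{equation}
\theta:=q^{1/2}\geq4,\qquad\rho:=\theta\,2^{-d/2}\leq\theta^{-1}.
\end{equation}

We attach a tile to each cube as follows. Since $16d$ divides $q$, there is a map $\gamma_n$ from $\F_q$ onto the range of $\sigma_n$ whose fibers all have the same size. Let $Q\in\D_n$ have coordinates $(\alpha,\beta)$ in its plane. In that plane, take the line of slope $\gamma_n(\alpha)$ through $(\alpha,\beta+1)$, and attach to $Q$ the tile on this line. The line does not contain $Q$, and every tile in $\B_n$ is attached to exactly $q/(16d)$ cubes.

For $x\in\Sigma$, let $Q_n(x)\in\D_n$ be the cube containing $x$. Let $B_n(x)$ be the tile attached to it, and let $B'_n(x)$ be the partner of this tile. Then
\begin{equation}\label{eq:ring}
B_n(x)\cup B'_n(x)\subseteq Q_{n-1}(x)\setminus Q_n(x),
\end{equation}
and $B_n(x)$ is uniformly distributed in $\B_n$ when $x$ has distribution $\mu$. For a measurable function $f$, define
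\begin{equation}\label{eq:Ynorm}
\|f\|_\Y:=\sup_{x\in\Sigma}\ \sum_{n\geq1}\theta^n\|\one_{B_n(x)}f\|_2.
\end{equation}
Every tile occurs in \eqref{eq:Ynorm}, and every cube of $\D_n$ is covered by two tiles of $\B_n$. Therefore,
\begin{equation}\label{eq:cube}
\|\one_Qf\|_2\leq2\,\theta^{-n}\|f\|_\Y\qquad\text{for every }Q\in\D_n\text{ and }n\geq1.
\end{equation}
In particular, \eqref{eq:Ynorm} dominates a multiple of $\|f\|_2$. It is also lower semicontinuous on $L^2$, so the functions for which it is finite form a Banach function lattice. This lattice contains $L^\infty$, since $\theta^na_n^{1/2}\leq q^{1/2}\rho^n$.

\begin{definition}
The space $\Y=\Y(d,q)$ is the closure of $L^\infty$ with respect to the norm \eqref{eq:Ynorm}.
\end{definition}

\begin{proposition}\label{prop:Yupper}
The space $\Y(d,q)$ is a separable Banach function lattice with order continuous norm, and it has the BPAP. Moreover, for every $L\geq1$ it has the BAP with constant
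\begin{equation}\label{eq:Yupper}
1+\frac{2q^{1/2}}{L}+4q\,(8d+1)^{L/2}\,2^{-d/2}.
\end{equation}
\end{proposition}

\begin{proof}
The closure of an order ideal is an order ideal, so $\Y$ is a Banach function lattice. For bounded $f$ we have
\begin{equation}
\|f\|_\Y\leq\sum_{n\geq1}\theta^n\min\big\{\|f\|_2,\ a_n^{1/2}\|f\|_\infty\big\}.
\end{equation}
Thus bounded a.e. convergence implies convergence in $\Y$, and step functions are dense. If $f_k$ decreases to $0$ a.e. and $f_1\in\Y$, then $f_k\leq\min\{f_k,|h|\}+|f_1-h|$ for every $h\in L^\infty$. Hence $\limsup_k\|f_k\|_\Y\leq\|f_1-h\|_\Y$, and the norm is order continuous.

Take $L_n=L$ for all $n$, and write $R:=(8d+1)^L$. Let $\|f\|_\Y\leq1$ and $x\in\Sigma$. The set $B'_n(x)$ is covered by $q$ cubes of $\D_n$, so \eqref{eq:cube} gives $\theta^n\|\one_{B'_n(x)}f\|_2\leq2q^{1/2}$. By Proposition \ref{prop:Sn}$(b)$ and $(c)$,
\begin{equation}
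\sum_{k\leq n}\theta^k\|\one_{B_k(x)}S_nf\|_2\leq1+\frac{2q^{1/2}}L.
\end{equation}
For $k>n$ we have $B_k(x)\subseteq Q_n(x)$. Proposition \ref{prop:Sn}$(d)$ and \eqref{eq:cube} then give
\begin{align}
\sum_{k>n}\theta^k\|\one_{B_k(x)}S_nf\|_2&\leq2\sum_{k>n}\theta^{k-n}(a_kN_nR)^{1/2}\nonumber\\
&\leq2(qR)^{1/2}\sum_{j\geq1}\rho^j\leq4qR^{1/2}2^{-d/2}.
\end{align}
Hence $\|S_n\|_{\Y\to\Y}$ is at most \eqref{eq:Yupper} for every $n$, and Lemma \ref{lem:criterion} applies. For $L=1$ the operators $S_n=P_n$ are positive, which gives the BPAP.
\end{proof}

\subsection{Lower bounds for the approximation constants}

In contrast with Section \ref{sec:main}, all generations now have the same parameters, so we cannot add up their contributions. We test all of them at once instead. As in the coding argument of Maurey and Rosenthal \cite{MauRos77}, two branches interact appreciably only near the place where they separate.

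\begin{lemma}\label{lem:branch}
For $x\in\Sigma$ and $m\geq1$, define
\begin{equation}\label{eq:FG}
f_x:=\sum_{n=1}^m\theta^{-n}a_n^{-1/2}\one_{B'_n(x)},\qquad g_x:=\sum_{n=1}^m\theta^na_n^{-1/2}\one_{B_n(x)}.
\end{equation}
Then $\|f_x\|_\Y\leq5/\theta$, and $\int_\Sigma|f|\,g_x\,d\mu\leq\|f\|_\Y$ for every $f\in\Y$.
\end{lemma}

\begin{proof}
The second assertion follows from the Cauchy--Schwarz inequality on each tile. For the first, fix $y\in\Sigma$ and write $t_k:=\theta^k\|\one_{B_k(y)}f_x\|_2$. If $Q_k(x)=Q_k(y)$, then $B_k(y)=B_k(x)$. By \eqref{eq:ring}, this tile is disjoint from every $B'_n(x)$, so $t_k=0$. We may therefore assume that $x\neq y$. Let $j$ be the least index with $x_j\neq y_j$, so that $t_k=0$ for $k<j$.

Since $B_j(y)\subseteq Q_{j-1}(x)$, only the terms of $f_x$ with $n\geq j$ contribute to $t_j$. Using Lemma \ref{lem:tiles}$(b)$ for the term $n=j$, we get
\begin{equation}
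t_j\leq q^{-1/2}+\sum_{n>j}\theta^{j-n}\leq\frac3\theta.
\end{equation}
For $k>j$ we have $B_k(y)\subseteq Q_j(y)\subseteq Q_{j-1}(x)\setminus Q_j(x)$. Only the term $n=j$ can contribute, so
\begin{equation}
t_k\leq\theta^{k-j}(a_k/a_j)^{1/2}=\rho^{k-j}.
\end{equation}
Hence $\sum_kt_k\leq3/\theta+2\rho\leq5/\theta$.
\end{proof}

\begin{proposition}\label{prop:Ylower}
If $\Y(d,q)$ has the BAP with constant $C$, then $C\geq q^{1/2}/(40d)$. If it has the BPAP with constant $C$, then $C\geq q^{1/2}/20$.
\end{proposition}

\begin{proof}
For each $B\in\B_{n,\lambda}$, let $\kappa_B$ be one of the kernels $\delta_n$ and $\delta_{n,\lambda}$. We claim that
\begin{equation}\label{eq:claim}
\Big|\Big\langle T,\ \frac1{8d}\sum_{n=1}^m\sum_{B\in\B_n}(\one_B\otimes\one_{B'})\,\kappa_B\Big\rangle\Big|\leq\frac5\theta\,\|T\|
\end{equation}
for every operator $T$ on $\Y$ and every $m\geq1$.

Fix $x\in\Sigma$. Let $\varphi_1,\dots,\varphi_m$ be independent random step functions, where $\varphi_n$ satisfies \eqref{eq:signs} with $\kappa=\kappa_{B_n(x)}$. Multiply the $n$-th term of both sums in \eqref{eq:FG} by $\varphi_n$, and call the resulting functions $\widetilde f_x$ and $\widetilde g_x$. Then $|\widetilde f_x|\leq f_x$ and $|\widetilde g_x|\leq g_x$, so Lemma \ref{lem:branch} gives $|\langle T,\widetilde g_x\otimes\widetilde f_x\rangle|\leq5\|T\|/\theta$. The cross terms have mean zero, and hence
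\begin{equation}
\E\,(\widetilde g_x\otimes\widetilde f_x)=\sum_{n=1}^ma_n^{-1}\,(\one_{B_n(x)}\otimes\one_{B'_n(x)})\,\kappa_{B_n(x)}.
\end{equation}
Now average over $x$. Since $B_n(x)$ is uniformly distributed among the $8d/a_n$ tiles of $\B_n$, this proves \eqref{eq:claim}.

Let $T$ be compact, and choose $\kappa_B=\delta_{n,\lambda}$. By \eqref{eq:exact}, the kernel in \eqref{eq:claim} is $(\delta_1-\delta_{m+1})/(8d)$. Letting $m\to\infty$ and using Lemma \ref{lem:kernels}, we obtain
\begin{equation}\label{eq:lower1}
\langle T,\delta_1\rangle\leq\frac{40d}\theta\,\|T\|.
\end{equation}
If $T$ is also positive, choose $\kappa_B=\delta_n$ instead. The kernel in \eqref{eq:claim} is now $\sum_{n=1}^mw_n$, which is at least $(\delta_1-\delta_{m+1})/4$ by \eqref{eq:domination}. Using \eqref{eq:pairing} and letting $m\to\infty$, we get
\begin{equation}\label{eq:lower2}
\langle T,\delta_1\rangle\leq\frac{20}\theta\,\|T\|.
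\end{equation}
Finally, $\langle T,\delta_1\rangle$ is as close to $1$ as we wish once $T$ is close enough to the identity on the finite set $\{\one_Q:Q\in\D_1\}$. The two assertions follow from \eqref{eq:lower1} and \eqref{eq:lower2}.
\end{proof}

The main result of this section follows from two different choices of $q$.

\begin{theorem}\label{thm:bounded}
Let $\varepsilon>0$. There are separable Banach function lattices $\Y_1$ and $\Y_2$ with order continuous norm such that:
\begin{enumerate}
\item $\Y_1$ has the PAP and fails the BAP.
\item $\Y_2$ has the PAP and the BAP with constant $1+\varepsilon$, and it fails the BPAP.
\end{enumerate}
\end{theorem}

\begin{proof}
If $d\geq64$ is a power of $2$, then both $q=d^4$ and $q=16d$ satisfy \eqref{eq:dq}. For $q=16d$ and $L=d^{3/4}$, the constant \eqref{eq:Yupper} tends to $1$ as $d\to\infty$. Choose $j_0\geq6$ so that it is at most $1+\varepsilon$ whenever $d\geq2^{j_0}$. Define
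\begin{equation}
\Y_1:=\Big(\bigoplus_{j\geq j_0}\Y(2^j,2^{4j})\Big)_{\ell^2},\qquad
\Y_2:=\Big(\bigoplus_{j\geq j_0}\Y(2^j,2^{j+4})\Big)_{\ell^2}.
\end{equation}
These are separable Banach function lattices with order continuous norm.

The projections onto the initial finite sums are positive contractions which converge to the identity uniformly on compact sets. On each finite sum we can use the operators given by Proposition \ref{prop:Yupper} in every summand. It follows that both lattices have the PAP, and that $\Y_2$ has the BAP with constant $1+\varepsilon$.

Conversely, compression shows that the BAP and the BPAP pass to each summand with the same constant. By Proposition \ref{prop:Ylower}, every BAP constant of $\Y(d,d^4)$ is at least $d/40$, and every BPAP constant of $\Y(d,16d)$ is at least $d^{1/2}/5$. Hence $\Y_1$ fails the BAP and $\Y_2$ fails the BPAP.
\end{proof}

\section{Applications}\label{sec:applications}

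\subsection{Relations among the approximation properties}

By definition,
\begin{equation}\label{eq:trivial}
\mathrm{BPAP}\Longrightarrow\mathrm{BAP}\Longrightarrow\mathrm{AP}\qquad\text{and}\qquad\mathrm{BPAP}\Longrightarrow\mathrm{PAP}\Longrightarrow\mathrm{AP}.
\end{equation}
Our examples show that there are no other relations.

\begin{corollary}
Every subset of $\{\mathrm{AP},\mathrm{BAP},\mathrm{PAP},\mathrm{BPAP}\}$ which is closed under the implications \eqref{eq:trivial} is exactly the set of those properties enjoyed by some separable Banach lattice.
\end{corollary}

\begin{proof}
There are six such subsets. The empty set is realized by Szankowski's lattice \cite{Sza76}, and the full set by $\ell^2$. The sets $\{\mathrm{AP},\mathrm{BAP}\}$, $\{\mathrm{AP},\mathrm{PAP}\}$, and $\{\mathrm{AP},\mathrm{BAP},\mathrm{PAP}\}$ are realized by $\V$, $\Y_1$, and $\Y_2$, respectively (cf. Theorems \ref{thm:main} and \ref{thm:bounded}). A direct sum of two lattices has one of the four properties if and only if both summands do. Hence $\V\oplus\Y_1$ realizes $\{\mathrm{AP}\}$.
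\end{proof}

\subsection{Traces of positive operators}

An operator $U$ on a Banach space is {\tt nuclear} if $Uf=\sum_ig_i(f)f_i$ with $\sum_i\|g_i\|\,\|f_i\|<\infty$. When the space has the AP, the number $\sum_ig_i(f_i)$ depends only on $U$ (cf. \cite[Theorem 1.e.4]{LinTza77}), and it is called the {\tt trace} of $U$. A matrix with nonnegative entries has nonnegative trace. This does not extend to Banach lattices.

\begin{corollary}
On the uniformly convex lattice $\V$ of Theorem \ref{thm:main} there is a positive nuclear operator $U$ with trace $-1$. For every Schauder basis $\{e_k\}_k$ of $\V$, with coordinate functionals $\{e_k^*\}_k$, one has
\begin{equation}
\sum_{k=1}^\infty e_k^*(Ue_k)=-1.
\end{equation}
\end{corollary}

\begin{proof}
Let $Uf:=\sum_ig_i(f)f_i$, with $f_i$ and $g_i$ as in Theorem \ref{thm:main}$(c)$. Its trace is $-1$. Given $f\geq0$ in $\V$ and $g\geq0$ in $\V^*$, apply \eqref{eq:obstruction} to the positive rank one operator $T=g(\cdot)f$. This gives $g(Uf)\geq0$, so $U$ is positive. If $\pi_m$ is the $m$-th basis projection, then
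\[
\sum_{k=1}^me_k^*(Ue_k)=\sum_ig_i(\pi_mf_i),
\]
and the right-hand side tends to $-1$ by dominated convergence.
\end{proof}

\subsection{The Hardy--Littlewood maximal operator}

Consider a Banach function lattice over a space of homogeneous type, with order continuous norm, on which the Hardy--Littlewood maximal operator is bounded. It is shown in \cite[Proposition 4.2 and Theorem 4.3]{Mar26} that finite rank dyadic averaging operators are then uniformly bounded and approximate the identity uniformly on compact sets. These operators are positive, so such a lattice has the BPAP. Since the BPAP is invariant under lattice isomorphisms, we obtain the following limitation on that criterion.

\begin{corollary}
The lattices $\X$ and $\V$ of Section \ref{sec:main}, and the lattice $\Y_2$ of Theorem \ref{thm:bounded}, have order continuous norm and the BAP. None of them is lattice isomorphic to a Banach function lattice over a space of homogeneous type on which the Hardy--Littlewood maximal operator is bounded.
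\end{corollary}

\end{document}
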